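\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\lr}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\hd}{\operatorname{hd}}
\newcommand{\w}{\operatorname{wt}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Twisted conjugacy and conjugacy growth]{Twisted conjugacy classes and conjugacy growth in finitely presented groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An endomorphism $\psi$ of a group $P$ partitions $P$ into twisted conjugacy classes, the orbits of the action $g.x=gx\psi(g)^{-1}$. We construct a finitely presented torsion-free group $P$, containing non-abelian free subgroups, and an injective endomorphism $\psi$ whose positive powers each have a single twisted conjugacy class. In the associated ascending HNN extension $\Gamma$, two non-trivial elements are conjugate if and only if they have the same image in $\bz$. Thus $\Gamma$ is a finitely presented group of exponential growth and linear conjugacy growth, which settles a problem of Guba and Sapir. It also disproves a conjecture of Ciobanu, Evetts and Ho on conjugacy growth series, and a conjecture of von Puttkamer and Wu on groups covered by the conjugates of finitely many virtually cyclic subgroups.
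\end{abstract}
\maketitle

\section{Introduction}
Let $\psi$ be an endomorphism of a group $P$. Two elements $x,y$ are \emph{$\psi$-twisted conjugate} if $y=gx\psi(g)^{-1}$ for some $g\in P$, and the number of equivalence classes is the Reidemeister number $R(\psi)$. When $\psi$ is injective one can form the ascending HNN extension
\begin{equation}\label{hnn}
\Gamma=\langle P,t\mid t^{-1}xt=\psi(x),\ x\in P\rangle .
\end{equation}
We write $\chi:\Gamma\lr\bz$ for the exponent sum in $t$. The conjugacy classes of $\Gamma$ outside $\ker\chi$ are governed by the twisted conjugacy classes of the powers of $\psi$. The \emph{conjugacy growth function} of a finitely generated group counts the conjugacy classes that meet the ball of radius $n$.

The theory of the $R_\infty$-property, which goes back to Fel'shtyn and Hill \cite{fh}, asks which conditions on an infinite group force it to have many conjugacy classes, twisted or ordinary. Mubeena and Sankaran \cite{ms} obtained infinitely many twisted classes for abelian extensions of several linear and hyperbolic groups. They also recall that finite generation alone forces nothing: Ivanov and Osin \cite{osin} constructed infinite finitely generated groups with finitely many conjugacy classes. In fact every non-decreasing function of at most exponential growth is equivalent to a conjugacy growth function \cite{ho}.

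These exotic groups are limits of small cancellation quotients and are not finitely presented. Finite presentability was expected to make a difference. Guba and Sapir \cite{gs} raised the problem of whether a finitely presented group of exponential growth can have subexponential conjugacy growth. This cannot happen for solvable \cite{bc}, linear \cite{bclm} or acylindrically hyperbolic groups \cite{ho}. Ciobanu, Evetts and Ho \cite{ceh} conjectured that the conjugacy growth series of a finitely presented group is transcendental unless the group is virtually abelian. Von Puttkamer and Wu \cite{pw} conjectured that a finitely presented group with property BVC is virtually cyclic. Here BVC means that there are finitely many virtually cyclic subgroups such that every virtually cyclic subgroup is conjugate into one of them.

Our main result answers all three questions. Recall that the \emph{power problem} is to decide, given $x$ and $g$, whether $x\in\langle g\rangle$.

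\begin{theorem}\label{main}
Let $G$ be a finitely generated torsion-free group with solvable power problem. There exist a finitely presented torsion-free group $P$ containing $G$, and an injective endomorphism $\psi$ of $P$, such that:\\
(i) $R(\psi^n)=1$ for every $n\geq1$;\\
(ii) two non-trivial elements of the finitely presented group $\Gamma$ in \eqref{hnn} are conjugate if and only if they have the same image under $\chi$.
\end{theorem}

\begin{corollary}\label{cor}
There is a finitely presented torsion-free group $\Gamma$, containing a non-abelian free subgroup, such that:\\
(i) for some finite generating set, the ball of radius $n\geq1$ meets exactly $2n+2$ conjugacy classes;\\
(ii) the conjugacy growth series of $\Gamma$ is rational for every finite generating set;\\
(iii) $\Gamma$ is the union of the conjugates of two cyclic subgroups, and so has BVC.
\end{corollary}

The closest earlier work is that of Ol'shanskii and Sapir \cite{os}, who combined a Higman embedding \cite{higman} with an ascending HNN extension to obtain finitely presented non-amenable torsion-by-cyclic groups. We take that combination from them, but use Bass--Serre theory in place of graded diagrams.

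In \S3 we set up a Higman embedding that is compatible with quotients. (Embeddings with related properties were obtained by Wagner \cite{wagner} using $S$-machines.) Kleene's recursion theorem then produces a finitely presented group $P$, with a copy $\psi(P)$ of itself, in which every equation $y=h\psi^n(y)$ has a solution. Say that $x$ has depth at least $j$ if it lies in the normal closure of $\psi^j(P)$. The construction makes all elements of finite depth conjugate in $\Gamma$. The main difficulty is to show that the self-reference creates no non-trivial element of infinite depth. This is done in \S4, by a descent argument modelled on the contraction property of self-similar groups. The tools are collected in \S2.

\section{Preliminaries}
We write $F(\Omega)$ for the free group on a set $\Omega$, and $N^V$ for the normal closure of $N$ in $V$. Decision problems refer to a given computable generating set, which may be infinite. A solution of the power problem includes one of the word problem. For graphs of groups we refer to \cite{serre}.

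\begin{lemma}\label{effective}
Consider a computably given graph of groups in which the power problem in the vertex groups, and membership in the edge groups, are uniformly solvable. From these algorithms one can construct an algorithm for the power problem in the fundamental group.
\end{lemma}
\begin{proof}
Reduced forms are computable, so we can decide whether $g$ fixes a vertex of the tree. If it does not, the length of $x$ bounds the exponents $e$ for which $x=g^e$ is possible. If it does, conjugate $g$ into a vertex group and solve the problem there.
\end{proof}

We quote two embedding results. A finitely generated group with solvable word problem embeds without distortion in a finitely presented group with solvable word problem \cite[Theorem 1.1]{bors}; membership in the image is then decidable. Every finitely presented group is the quotient of a torsion-free hyperbolic group by a finitely generated normal subgroup \cite{rips}.

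\begin{lemma}\label{universal}
Let $\Theta_k$, $k\geq1$, be finitely generated free groups acting on non-empty computable sets $\Omega_k$, all uniformly computably. There is a finitely presented torsion-free group $A$ with solvable power problem, together with uniformly computable embeddings $F(\Omega_k)\rtimes\Theta_k\lr A$ whose images are uniformly decidable.
\end{lemma}
\begin{proof}
Identify $\bigsqcup\Omega_k$ computably with $\bz$, and let $\Theta_k$ act trivially outside $\Omega_k$. The free product of all the $\Theta_k$ with an infinite cyclic group, acting by translations, is transitive on $\bz$. Embed it in the standard way in a free group $\Theta$ of rank two. The stabilizer $S$ of $0$ is a decidable subgroup of $\Theta$. The group
\[\Lambda=\langle\Theta,z\mid [S,z]=1\rangle=F(\Theta/S)\rtimes\Theta\]
has solvable word problem and contains the given groups as uniformly decidable subgroups.

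Embed $\Lambda$ as a decidable subgroup of a finitely presented group $U$ with solvable word problem. Let $\pi:\wt U\lr U$ be an epimorphism with finitely generated kernel, where $\wt U$ is torsion-free hyperbolic. Lift $\Theta$ to $\wt U$, and put $J=\pi^{-1}(z\Theta z^{-1})$. Then $J$ is finitely generated and decidable, and $J\cap\Theta=S$. Hence
\[A=\langle \wt U,z\mid [J,z]=1\rangle=F(\wt U/J)\rtimes\wt U\]
is finitely presented, torsion-free, and contains $\Lambda$. Its power problem is solvable by Lemma \ref{effective}. Membership in $\Lambda$ reduces to deciding whether an element $b\in\wt U$ lies in $\Theta$, and whether it lies in $\Theta J$. For the first, test whether $\pi(b)\in\Theta$ and compare $b$ with the lift of $\pi(b)$. The second holds exactly when $\pi(b)z\in\Theta z\Theta$, which Britton's lemma decides.
\end{proof}

Next we explain how to transport a metric through a graph of groups, by measuring angles at a vertex of the tree. In the rest of this section all groups lie in one ambient group, on which a conjugation-invariant function $\kappa$ with values in $[1,\infty]$ is given. Fix a subgroup $K$ with a left-invariant metric $d$ and normal subgroups $N_j\lhd K$, $j\geq0$.

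Let $V\geq K$. Given a pseudo-metric $d$ on $V$ that extends the metric of $K$ and is invariant under left multiplication by $K$, put
\[\|x\|=\sup_{g\in V}d(g,gx).\]
This function is symmetric and subadditive. We call $d$ a \emph{$C$-gauge} if the following hold.
\begin{itemize}
\item[(G1)] $d(g,gk)=0$ for $g\in V\setminus K$ and $k\in K$.
\item[(G2)] $\|x^e\|\leq C\kappa(x)\|x\|$ for all $e\in\bz$, whenever $\kappa(x)<\infty$.
\item[(G3)] If $1\neq x\in N_j^V$, there are $g\in V$ and $1\neq r\in N_j$ with
\[\max\{d(g,1),d(gx,r)\}\leq C\min\{d(g,K),d(gx,K),d(g,gx)\}.\]
\end{itemize}

Let $V'$ be the fundamental group of a graph of groups with $V$ as a vertex group. We call this splitting \emph{compatible} if, for each $j$, replacing $V$ by $V/N_j^V$ and the adjacent edge groups by their images gives a graph of groups, with the other vertex groups unchanged. Its fundamental group is then $V'/N_j^{V'}$.

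Let $o$ be the vertex of the Bass--Serre tree with stabilizer $V$. After adding a pendant edge if necessary, $o$ has a neighbour $*$, in a different orbit, with trivial stabilizer. We identify $g\in V'$ with $g*$. The set $\mathcal D$ of neighbours of $o$ then contains $V$. Let $\rho(g)\in\mathcal D$ be the neighbour of $o$ in the direction of $g$.

\begin{lemma}\label{extension}
Suppose that the splitting is compatible and that a $C$-gauge $d$ on $V$ has been extended to a $K$-invariant pseudo-metric on $\mathcal D$. Suppose that for each $\delta\in\mathcal D\setminus V$ there are $c\in V$ and $\omega\geq0$ such that
\begin{equation}\label{port}
d(g\delta,gc)\leq\omega\leq 2d(g\delta,\delta')\quad\text{for all }g\in V,\ \ \delta'\in (V\cup V\delta)\setminus\{g\delta\}.
\end{equation}
Then $d(g,g')=d(\rho(g),\rho(g'))$ is a $C'$-gauge on $V'$, where $C'$ depends only on $C$. The function $\|\cdot\|$ is unchanged on $V$.
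\end{lemma}
\begin{proof}
For $\delta\in V$ we take $c=\delta$ and $\omega=0$. If $g\notin V$ and $x\in V$, then $g$ and $gx$ are neighbours of $go\neq o$, so $\rho(g)=\rho(gx)$. This gives (G1) and the last assertion.

For (G2), fix $g$ and put $x_1=gxg^{-1}$ and $\delta_n=\rho(gx^n)$. Then $d(\delta_n,\delta_{n+1})\leq\|x\|$. Suppose first that $x_1o\neq o$. If $o$ lies on an axis of $x_1$, then $\delta_n$ takes at most three values. Otherwise, of any two consecutive terms at least one points towards the axis or fixed tree of $x_1$. In both cases $d(\delta_0,\delta_e)\leq2\|x\|$. Now suppose that $x_1\in V$. We may assume that $x_1\delta_0\neq\delta_0$. Take $c,\omega$ for $\delta_0$ and put $x_2=c^{-1}x_1c\in V$. By \eqref{port} we have $\omega\leq2\|x\|$ and $\|x_2\|\leq\|x\|+2\omega$. Therefore
\[d(\delta_0,\delta_e)\leq\|x_2^e\|+2\omega\leq(5C+4)\kappa(x)\|x\|.\]

For (G3), the geodesic from $1$ to $x$ maps to a closed path in the tree of $V'/N_j^{V'}$, so its image backtracks. This can happen only at a translate of $o$. Hence there are $g_0\in V'$ and $r_1\in N_j^V$ with $\rho(g_0x)=r_1\delta\neq\delta$, where $\delta=\rho(g_0)$. Take $c,\omega$ for $\delta$. Apply (G3) in $V$ to $x_1=c^{-1}r_1c$, obtaining $g_1$ and $r$, and put $g=g_1c^{-1}g_0$. By \eqref{port},
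\[\max\{d(g,g_1),d(gx,g_1x_1)\}\leq\omega\leq2\min\{d(g,K),d(gx,K),d(g,gx)\}.\]
The triangle inequality now gives (G3) for $g$ and $r$.
\end{proof}

\begin{remark}\label{cone}{\em
Suppose that each edge group $E\leq V$ satisfies $\|x\|\leq\omega_E$ for all $x\in E$. The points of $\mathcal D\setminus V$ are cosets $gE$. Join each coset to all its elements by segments of length $\omega_E$. This does not shorten distances in $V$, and \eqref{port} holds. In the resulting gauge, $\|x\|\leq\omega_E$ if $x$ lies in the other vertex group adjacent to $E$. The same bound holds for the stable letter of a loop, if one number $\omega_E$ is used at both ends. We call this extension \emph{coning}.}
\end{remark}

\section{A finitely presented group containing a copy of itself}
Let $Z=\{z_1,z_2,\dots\}$. Any program $q$ that prints words in $Z$ defines a group $Q$, with generators $Z$ and the printed words as relators. We first prove a form of Higman's theorem.

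\begin{proposition}\label{embedding}
There is a finite alphabet $X$ with the following property. From $q$ one can compute a finite presentation of a group $P$ on $X$, and words $\nu(z_m)\in F(X)$ which define an embedding $Q\lr P$, such that:\\
(i) For every $N\lhd Q$, the group $Q/N$ embeds in $P/N^P$. If the former is torsion-free, so is the latter. An algorithm for the power problem in $Q/N$ can be effectively converted into one for $P/N^P$.\\
(ii) Every $C$-gauge on $Q$ with $\|z_m\|\leq m$ for all $m$ extends to a $C'$-gauge on $P$ with $\|x\|\leq3$ for all $x\in X$. Here $C'$ depends only on $C$.
\end{proposition}
\begin{proof}
\emph{A complex.} Attach to the ray $[0,\infty)$, at each integer $m\geq1$, a circle of $m$ unit edges representing $z_m$. Call this graph $\Xi$. Let $Y_0=\Xi\times[0,\infty)$, a union of unit squares, and let $O\subset Y_0$ be the product of the two rays.

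Suppose that $q$ prints a non-empty word at its $n$th step. Represent it by an edge loop in $\Xi$ based at $0$. Lift this to a closed edge path in $Y_0$ that climbs one level after each edge and finally returns along $\{0\}\times[0,\infty)$. Place the path above height $n$ and above all earlier paths. If its length is $\ell$, attach along it a cylinder of $\ell\times\ell$ unit squares, and cap the free end with a zigzag strip of unit equilateral triangles.

Let $Y$ be the second barycentric subdivision of the resulting complex. It is a simplicial complex with $\pi_1(Y)=Q$. Its vertex degrees are bounded by an absolute constant. Every edge has length at most $1$ and lies in a triangle. For every $q$, the list of simplices at a given vertex is computable.

An excursion of a path into one of the attached discs can be pushed to the boundary of that disc without becoming longer. Indeed, either it stays in the cylinder and can be projected, or it has length at least $2\ell$. Two facts follow.
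\begin{itemize}
\item[(Y1)] A path of length $s$ with both ends in $O$ represents an element $z_{m_1}^{\pm1}\cdots z_{m_k}^{\pm1}$ with $\sum m_i\leq s$.
\item[(Y2)] Every point of a homotopically non-trivial loop of length $s$ is within distance $2s$ of $O$.
\end{itemize}

Colour the vertices greedily, using a fixed finite ordered set of colours, so that distinct vertices at most two edges apart have different colours. Orient the edges by increasing colour. The \emph{type} of a simplex is its set of colours. We use $c$ for types of triangles and $\alpha$ for types of edges. Distinct simplices of the same type are disjoint. If $\alpha\subset c$, an edge of type $\alpha$ that meets a triangle of type $c$ is one of its sides. Enumerate the triangles computably as $\Delta_0,\Delta_1,\dots$.

\smallskip
\emph{Three splittings.} Let $V_1$ be generated by the edges of $Y$, with one relation for each triangle. Then $V_1=Q*F(\tau_u)$, where $u$ runs over the vertices other than the base vertex, for which we put $\tau_u=1$. An edge from $u$ to $u'$ is an element $\tau_u^{-1}k\tau_{u'}$ with $k\in Q$.

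Let $F_c\leq V_1$ be generated by the sides of the triangles of type $c$, and $E_\alpha$ by the edges of type $\alpha$. For $\alpha\subset c$, the group $\langle E_\alpha,F_c\rangle$ is free on the edges of type $\alpha$ together with one further side of each triangle of type $c$. This is because these edges form a forest, so that even their images in $F(\tau_u)$ are free. In particular, $E_\alpha\cap F_c$ is free on the $\alpha$-sides of the triangles of type $c$.

For each $c$ let $D_c$ be generated by a letter $s_c$ and three letters $e_{c,\alpha}$, $\alpha\subset c$, subject to the triangle relation among the latter. It is free of rank three. Embed $F_c$ in $D_c$ by sending the $\alpha$-side of $\Delta_n$ to $s_c^ne_{c,\alpha}s_c^{-n}$. Let $V_2$ be obtained from $V_1$ by amalgamating each $D_c$ along $F_c$. Eliminating the edges of $Y$, we see that $V_2$ is the free product of the finitely many groups $D_c$ modulo the relations
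\begin{equation}\label{sides}
s_c^n\,e_{c,\alpha}\,s_c^{-n}=s_{c'}^{n'}\,e_{c',\alpha}\,s_{c'}^{-n'},
\end{equation}
where $\Delta_n,\Delta_{n'}$ have types $c,c'$ and a common side of type $\alpha$.

Put $D_{c,\alpha}=\langle s_c,e_{c,\alpha}\rangle$, and let $L_\alpha\leq V_2$ be generated by the $D_{c,\alpha}$ with $c\supset\alpha$. Since $D_{c,\alpha}\cap F_c=E_\alpha\cap F_c$, the normal form theorem shows that $L_\alpha$ is the amalgam of $E_\alpha$ with these groups. So the relations \eqref{sides} of type $\alpha$ are defining relations for $L_\alpha$.

Thus $L_\alpha=F(\Omega)\rtimes\Theta$, where $\Theta$ is free on the $s_c$ with $c\supset\alpha$. The $\Theta$-set $\Omega$ is obtained by taking one $s_c$-line for each such $c$, gluing the lines as prescribed by \eqref{sides}, and completing the action freely. It is computable, uniformly in $q$ and $\alpha$. Apply Lemma \ref{universal} once, to the family of all pairs $(q,\alpha)$, to get a group $A$ that does not depend on $q$.

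Let $P$ be obtained from $V_2$ by amalgamating a copy $A_\alpha$ of $A$ along each $L_\alpha$. The relations \eqref{sides} hold in the groups $A_\alpha$. Hence $P$ is the free product of the $D_c$ and the $A_\alpha$ modulo finitely many relations, which identify the two copies of the generators of each $L_\alpha$. Let $X$ consist of the generators of these factors. The presentation and the words $\nu(z_m)$ are computable from $q$.

\smallskip
\emph{Proof of (i).} The freeness statements above were checked in $F(\tau_u)$. So they remain true when $Q$ is replaced by $Q/N$, and $P/N^P$ is built from $Q/N$ by the same three splittings, with the same edge groups. This gives the first two assertions, and shows that the splittings are compatible.

For the third assertion we use Lemma \ref{effective}. To test membership in $\langle E_\alpha,F_c\rangle$, find the only candidate from the image in $F(\tau_u)$ and then solve a word problem. In this free group, $E_\alpha$ and $F_c$ are generated by decidable subsets of a basis, so $E_\alpha$, $F_c$ and $E_\alpha F_c$ are decidable. Likewise $F_c$ and $D_{c,\alpha}F_c$ are decidable in $D_c$. Membership in $L_\alpha$ can therefore be tested syllable by syllable on a reduced form in $V_2/N^{V_2}$. Membership in $L_\alpha$ within $A_\alpha$ is decidable by Lemma \ref{universal}.

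\smallskip
\emph{Proof of (ii).} Regard $V_1$ as the fundamental group of a graph of groups with two vertices, carrying $Q$ and the trivial group, and with one edge for each vertex of $Y$. Then $\mathcal D=\{k\tau_u\}$ is the vertex set of the universal cover $\wt Y$.

The components of the preimage of $O$ in $\wt Y$ are labelled by the elements of $Q$. Give $\wt Y$ the path pseudo-metric in which one may also jump from any point labelled $g$ to any point labelled $g'$, at cost $d(g,g')$. By (Y1) and the assumption $\|z_m\|\leq m$, this extends $d$. For $\delta\in\mathcal D$, let $\omega$ be its distance from the preimage of $O$, and let $c$ be the label of a nearest point. Then \eqref{port} holds. Indeed, a path from $g\delta$ that reaches the preimage of $O$ has length at least $\omega$, and (Y2) applies to any other path to a different translate of $\delta$. Lemma \ref{extension} gives a gauge on $V_1$.

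When $g$ is multiplied on the right by an edge of $Y$, the point $\rho(g)$ either stays fixed or moves along a lift of that edge. Simplices of one type are disjoint, so $\|x\|\leq1$ for all $x$ in $F_c$ or $E_\alpha$. Coning with $\omega=1$ gives a gauge on $V_2$ with $\|x\|\leq1$ on each $D_c$. Every $x\in L_\alpha$ has a reduced form whose $V_1$-syllables lie in $E_\alpha$, so $\|x\|\leq3$. Coning with $\omega=3$ finishes the proof.
\end{proof}

We now choose the program. Start with a $1$-gauge, apply Lemma \ref{extension} once, and then apply Proposition \ref{embedding}(ii). Let $C_0\geq1$ be an integer bounding the resulting absolute constant, and put
\[\eps=\frac1{1000(C_0+1)},\qquad M=\frac{2C_0}{\eps},\qquad \lambda=\frac3\eps .\]

By the recursion theorem \cite{rogers}, the instructions for $q$ may refer to $q$ itself, and hence to the presentation of $P$ and the words $\nu(z_m)$. The program first reserves generators $\bar x\in Z$ of index at least $\lambda$, one for each $x\in X$, and further generators for $G$. We write $\bar w$ for the copy of $w\in F(X)$ in the letters $\bar x$, and $\ell(w)$ for the length of $w$. Define an endomorphism $\psi$ of $F(X)$ by $\psi(x)=\nu(\bar x)$.

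List all pairs $(h_i,n_i)$, $i\geq1$, with $h_i\in F(X)$ and $n_i\geq1$. For $r\in\bz/n_i\bz$ put $h_{i,r}=h_i$ if $r=0$, and $h_{i,r}=1$ otherwise. Let
\[H_{i,r,N}=h_{i,r}\,\psi(h_{i,r+1})\cdots\psi^{N-1}(h_{i,r+N-1}).\]
Let $L(i,N)$ be the largest length of $H_{i',r,N'}$ with $i'\leq i$ and $N'\leq N$. Put $f(s)=(2+\max_{x\in X}\ell(\psi(x)))s^2$ and $m_i=n_1\cdots n_i$. Starting from $W_0=T_0=1$, the program computes
\begin{equation}\label{constants}
\begin{aligned}
B_i&=100W_{i-1}\bigl(W_{i-1}+L(i,T_{i-1})\bigr),& T_i&=T_{i-1}(S_i+1),\\
S_i&=2f^{m_i}(10B_i)+2L(i,m_i),& W_i&=4S_i/\eps,
\end{aligned}
\end{equation}
where $f^m$ denotes the $m$th iterate of $f$.

The program then runs the following three tasks in parallel. A \emph{new} generator is always taken with larger index than all those used before.
\begin{itemize}
\item[(R1)] Print the relators of $G$. Print $\bar w$ for every $w\in F(X)$ such that, in $P$, either $w=1$ or $w=\psi^n(w)$ for some $n\geq1$.
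\item[(R2)] For each $i$, take new generators $\eta_{i,r}$, $r\in\bz/n_i\bz$, of index at least $\lambda W_i$. Put $y_{i,r}=h_{i,r}\,\nu(\eta_{i,r+1})\in F(X)$, and print the relations $\eta_{i,r}=\overline{y_{i,r}}$.
\item[(R3)] Whenever a pair $w,w'\in F(X)$ is first \emph{certified}, say at depth $j$, take a new generator $\theta$ of index at least $\lambda M^{j+1}(\ell(w)+\ell(w'))$. Print the relation $\theta^{-1}\bar w\theta=\bar w'$.
\end{itemize}

It remains to define certification. Whatever is printed in (R3), task (R1) makes $\psi$ an endomorphism of $P$. If $w=\psi^n(w)$, then (R1) gives $\psi(w)=1$, and so $w=1$. Therefore
\begin{equation}\label{periodic}
\psi\text{ has no non-trivial periodic points in }P,
\end{equation}
and the relators $\bar w$ of (R1) present a copy of $P$. Task (R2) gives $y_{i,r}=h_{i,r}\psi(y_{i,r+1})$ in $P$, and hence
\begin{equation}\label{lang}
y_{i,r}=H_{i,r,N}\,\psi^N(y_{i,r+N})\quad\text{for all }N\geq1.
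\end{equation}

Let $R_j$ be the normal closure of $\psi^j(P)$ in $P$, and put $P_j=P/R_j$. Define the \emph{depth} of $x\in P$ as $v(x)=\sup\{j:x\in R_j\}$. Let $Q_j$ be the quotient of $Q$ obtained by killing all $\bar w$ with $w\in R_j$. Eliminating the $\eta_{i,r}$, we have
\begin{equation}\label{Qj}
Q_j=\langle P_j*G*F,\ \theta\mid \theta^{-1}w\theta=w'\rangle,
\end{equation}
with one letter $\theta$ for each certified pair. Here $F$ is free on the generators that are never used. Task (R2) uses arbitrarily large indices, so the role of any given $z_m$ can be found by running $q$.

We define procedures $\mathsf A_j$ for the power problem in $P_j$. The group $P_0$ is trivial, which gives $\mathsf A_0$. To obtain $\mathsf A_{j+1}$ from $\mathsf A_j$, treat \eqref{Qj} as an HNN extension, and apply Lemma \ref{effective} and then Proposition \ref{embedding}(i). A pair is \emph{certified at depth $j$} if $\mathsf A_0,\dots,\mathsf A_j$ report that both words are trivial, and $\mathsf A_{j+1}$ reports that both are non-trivial. This completes the definition of $q$. It does not presuppose that the procedures halt or are correct.

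\begin{lemma}\label{correct}
Each $P_j$ is torsion-free, and each $\mathsf A_j$ is a correct algorithm. The group $Q$ is an HNN extension of $P*G*F$ over infinite cyclic subgroups of $P$. The map $\psi$ is injective, and $v(\psi(x))=v(x)+1$. If $v(w)=v(w')<\infty$, then $\psi(w)$ and $\psi(w')$ are conjugate in $P$.
\end{lemma}
\begin{proof}
Assume the first sentence for all indices up to $j$. The words of a pair certified at depth at least $j$ are both trivial in $P_j$. Those of a pair certified at smaller depth are both non-trivial in $P_j$, and so have infinite order. Thus \eqref{Qj} really is an HNN extension, and Proposition \ref{embedding}(i) gives the first sentence for $j+1$. It also shows that $\psi$ induces an embedding $P_j\lr P_{j+1}$, which gives the formula for $v$.

The certified pairs are therefore exactly the pairs of equal finite depth. Their members have infinite order in $P$. The remaining statements follow, since $Q$ embeds in $P$.
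\end{proof}

Since any element of finite depth becomes conjugate to its square, cyclic subgroups are distorted, and word length is unsuitable for a descent argument. We use instead the following \emph{expressions} and their \emph{weights}.
\begin{itemize}
\item A letter of $X^{\pm1}$ has weight $1$, and a symbol $y_{i,r}^{\pm1}$ has weight $W_i$.
\item The weight of a product is the sum of the weights of its factors.
\item If $E$ represents an element of finite depth $j$ and $e\in\bz$, then the formal power $E^e$ has weight $M^{j+1}\w(E)$.
\end{itemize}
Let $|x|$ be the least weight of an expression for $x\in P$. Letters of $X^{\pm1}$ and formal powers will be called \emph{plain factors}. From now on $K=\psi(P)$.

\begin{proposition}\label{metric}
There is a $K$-invariant pseudo-metric $d$ on $P$ such that:
\begin{itemize}
\item[(D1)] $d(\psi(x),\psi(x'))=|x^{-1}x'|$.
\item[(D2)] $d(g,gk)=0$ for $g\notin K$ and $k\in K$.
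\item[(D3)] $\|x\|\leq2|x|$ for all $x$, and $\|E\|\leq\eps\w(E)$ for every plain factor $E$.
\item[(D4)] If $1\neq x\in R_{j+1}$, there are $g\in P$ and $1\neq x^*\in R_j$ with
\[\max\{d(g,1),d(gx,\psi(x^*))\}\leq C_0\min\{d(g,K),d(gx,K),d(g,gx)\}.\]
\end{itemize}
\end{proposition}
\begin{proof}
Take $\kappa=M^v$ and $N_j=\psi(R_j)$, so that $N_j^P=R_{j+1}$. The formula $d(\psi(x),\psi(x'))=\lambda|x^{-1}x'|$ defines a $1$-gauge on $K$.

The group $Q$ splits with vertex groups $K$ and $G*F$. They are joined by an edge with trivial group, and there is a loop at $K$ for each letter $\theta$. This splitting is compatible by \eqref{Qj}. Apply coning, with $\omega=0$ for the trivial edge group, and with $\omega=\lambda M^{j+1}(\ell(w)+\ell(w'))$ for a pair of depth $j$. The indices of the generators were chosen so that $\|z_m\|\leq m$ for all $m$. By Proposition \ref{embedding}(ii) we obtain a $C_0$-gauge on $P$. Divide it by $\lambda$.

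Now (D1), (D2) and (D4) hold, and $\|x\|\leq\eps$ for $x\in X$. Also
\[\|y_{i,r}\|\leq\|h_{i,r}\|+|y_{i,r+1}|\leq2W_i.\]
If $\|E\|\leq2\w(E)$, then (G2) gives $\|E^e\|\leq(2C_0/M)\w(E^e)=\eps\w(E^e)$. So (D3) follows by induction on expressions.
\end{proof}

\section{Proof of the main theorem}
Our aim is to prove that $\bigcap_jR_j=1$. Property (D4) replaces an element of large depth by another one, and by (D3) this shrinks all plain factors. The elements $y_{i,r}$ need not shrink, however, and by \eqref{lang} they release new material at every step. We will use a cost function that ignores this material.

In each coset $xK$ fix an element $\hd(x)$ for which $|\hd(x)|$ is least, and define $\partial x$ by
\[x=\hd(x)\,\psi(\partial x).\]
Then $\partial(x\psi(k))=(\partial x)k$. We claim that
\begin{equation}\label{head}
d(h^{-1},1)\leq\eps|h|\quad\text{whenever }h=\hd(h).
\end{equation}
Read a least-weight expression for $h$ as a path from $h^{-1}$ to $1$, splitting each factor $y_{i,r}$ as $h_{i,r}\psi(y_{i,r+1})$. No portion $\psi(y_{i,r+1})^{\pm1}$ is traversed inside $K$, since the part of the path before it would be a lighter representative of $hK$. By (D2) and (D3), each factor $y_{i,r}^{\pm1}$ therefore contributes at most $2B_i\leq\eps W_i$. The plain factors are covered by (D3). This proves \eqref{head}.

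Call the elements $\partial^jy_{i,r}$, $j\geq0$, \emph{special of level $i$}. The following statement will be proved by induction on $i$ in Proposition \ref{induction}.
\begin{itemize}
\item[(a$_i$)] Every special element of level $l\leq i$ has the form $gy_{l,r}$ with $|g|\leq B_l$.
\end{itemize}
For such an element $u$ it implies that $|u|\leq2W_l$ and $|\hd(u)|\leq2B_l$.

\smallskip
\emph{Strings.} Consider a finite sequence of factors, each of which is a plain factor or a \emph{special letter} $u^{\pm1}$. A special letter carries a level $l$ and has weight $W_l$. The \emph{markers} are the special letters and the two ends of the sequence. The ends have level $\infty$.

A \emph{bracket} is the interval between two markers that are not both ends. Its level is the smaller of their levels, and its interior consists of the factors strictly between them. Suppose we are given a set of brackets, any two of which are nested or overlap in at most a bounding marker. A factor is \emph{charged} to the smallest bracket whose interior contains it. If there is none, the factor is \emph{exposed}, and is charged to the whole sequence. The \emph{cost} of a bracket, or of the whole sequence, is the total weight charged to it.

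A \emph{string} is such a bracketed sequence in which every bracket of level $l$ has cost at most $B_l$. Let $\Phi(x)$ be the least cost of a string with product $x$. Clearly $\Phi(x)\leq|x|$.

Let $\beta$ be a bracket or the whole string. Each maximal bracket inside $\beta$ has a bounding letter that is charged to $\beta$. A letter of level $l$ bounds at most two of these brackets, each of level at most $l$. Since $W_l\geq4000B_l$, induction gives
\begin{equation}\label{raw}
\text{the total weight inside $\beta$ is at most twice the cost of }\beta.
\end{equation}
In particular, a string of cost less than $W_{i+1}$ has only special letters of level at most $i$. If (a$_i$) holds and $\Phi(x)<W_{i+1}$, it follows that $|x|\leq4\Phi(x)$.

\smallskip
\emph{Steps.} A \emph{step} from $x$ to $x^*$, with base point $g$, is of one of two kinds. In the first, $x^*=\partial x$ and $g=\hd(x)^{-1}$. In the second, $x^*$ and $g$ are given by (D4).

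Read a string for $x$ as a path from $g$ to $gx$, splitting each special element $u$ as $\hd(u)\psi(\partial u)$. A special letter \emph{survives} if its portion $\psi(\partial u)^{\pm1}$ is traversed inside $K$. The two ends always survive. All other factors \emph{die}.

\begin{lemma}\label{descent}
Assume \emph{(a$_i$)}. A step transforms a string for $x$ of cost $s<W_{i+1}$ into a string for $x^*$ of cost at most $s-D/2$, where $D$ is the total weight of the exposed factors that die. An exposed surviving letter $u^{\pm1}$ becomes an exposed letter $(\partial u)^{\pm1}$.
\end{lemma}
\begin{proof}
By (D2) and (D3), a dying special letter of level $l$ moves the path a distance at most $2|\hd(u)|\leq4B_l\leq\eps W_l$. So every dying factor moves it at most $\eps$ times its weight.

A \emph{gap} $p$ is the possibly empty sequence of factors between two consecutive surviving markers. Let $l$ be the smaller of the levels of these markers, and put $B(p)=B_l$. If both markers are ends, put $B(p)=0$.

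The element $x^*$ is the product, in order, of the letters $(\partial u)^{\pm1}$ coming from the survivors and of one element $p^*$ for each gap. Here $\psi(p^*)$ joins the final point of one portion $\psi(\partial u)^{\pm1}$ to the initial point of the next. For the first gap we start from $1$, and for the last we finish at $\psi(x^*)$. We claim that
\begin{equation}\label{gap}
|p^*|\leq\bigl(\w(p)+B(p)\bigr)/100.
\end{equation}

For a gap between two letters we have $\psi(p^*)=h_1^{-1}ph_2$, where each of $h_1,h_2$ is either $1$ or $\hd(u)$ for the adjacent letter. By (D1) and \eqref{head},
\[|p^*|\leq\eps(|h_1|+\w(p)+|h_2|).\]
Since $h_1K=ph_2K$, and each of $h_1,h_2$ is minimal in its coset, $|h_1|$ and $|h_2|$ differ by at most $|p|\leq2\w(p)$. The smaller of them is at most $2B(p)$. This gives \eqref{gap}.

In a step of the first kind the same argument covers the gaps at the ends, with $h_1=\hd(x)$ at the left end and $h_2=1$ at the right end. In a step of the second kind we use (D4). If some letter survives, then the first gap satisfies
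\[d(1,g)\leq C_0d(g,K)\leq C_0\eps(\w(p)+2B(p)),\]
and the last gap is symmetric. If no letter survives, both end errors are at most $C_0d(g,gx)\leq C_0\eps\w(p)$. In each case \eqref{gap} follows from the choice of $\eps$.

Replace every gap by a least-weight expression for $p^*$. Keep the brackets whose two markers both survive, and delete the others. In addition, bracket every gap between markers that are not both ends for which $\w(p)\leq B(p)$. A bracket that encloses just one gap then has admissible cost, by \eqref{raw} and \eqref{gap}.

Let $\beta$ be any other bracket that was kept, or the whole string. Write its old cost as $S+D$, where $S$ is the surviving weight and $D$ the dying weight. Each deleted bracket that is maximal inside $\beta$ has a dying bounding letter charged to $\beta$. So by \eqref{raw} the deletions transfer weight at most $D/50$ to $\beta$. A gap that is now charged to $\beta$ shrinks by a factor of at least $50$, by \eqref{gap}. The new cost of $\beta$ is therefore at most
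\[S+D/50+(D+D/50)/50\leq S+D/2.\]
Hence we have a string, of the stated cost. The new brackets have no surviving letters in their interiors, which gives the last assertion.
\end{proof}

\begin{proposition}\label{induction}
For every $i\geq0$, statement \emph{(a$_i$)} and the following statements hold.
\begin{itemize}
\item[(b$_i$)] Let $i\geq1$, let each of $u,u'$ be $1$ or special of level at most $i$, and let $|p|\leq8B_i$. If $u^{-1}pu'\in R_{T_i}$, then $u^{-1}pu'=1$.
\item[(c$_i$)] If $x\neq1$ and $\Phi(x)<W_{i+1}$, then $v(x)<T_i(\Phi(x)+1)$.
\item[(d$_i$)] If $\Phi(x)<W_{i+1}$, then $\Phi(\partial^{T_i}x)\leq\bigl(1-\frac1{12W_i}\bigr)\Phi(x)+1$.
\end{itemize}
\end{proposition}
\begin{proof}
For $i=0$ the strings in question have no special letters, so a step at least halves the cost. This gives (c$_0$) and (d$_0$). Let $i\geq1$, and assume the statements for $i-1$.

\smallskip
(a$_i$). Put $T=T_{i-1}$, $W=W_{i-1}$ and $L=W+L(i,T)$. Write $\partial^jy_{i,r}=g_jy_{i,r+j}$. Then $g_0=1$, and \eqref{lang} gives
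\[g_{j+N}=\partial^N(g_jH_{i,r+j,N}).\]
For $N\leq T$, appending $H_{i,r+j,N}$ to a string of cost less than $W_i$ raises the cost by at most $L$. This includes the cost of removing the outermost bracket at the right end together with all brackets inside it. By (d$_{i-1}$) and induction on $j$, we have $\Phi(g_j)\leq12WL$ whenever $T$ divides $j$. By Lemma \ref{descent}, $\Phi(g_j)\leq13WL$ for all $j$. All these costs are less than $W_i$, as required. Hence $|g_j|\leq52WL\leq B_i$.

\smallskip
(b$_i$). By (a$_i$) we can write $z=u^{-1}pu'=y^{-1}by'$, where $|b|\leq10B_i$ and each of $y,y'$ is $1$ or some $y_{l,r}$ with $l\leq i$. Put $N=m_i$. By \eqref{lang}, $y=H\psi^N(y)$ and $y'=H'\psi^N(y')$, where $H$ and $H'$ have length at most $L(i,N)$. A direct computation gives
\[z^{-1}\psi^N(z)=y'^{-1}wy',\qquad w=b^{-1}H\psi^N(b)H'^{-1}.\]
So $w\in R_{T_i}$.

Induction on expressions shows that $|\psi(x)|\leq f(|x|)$ for all $x$. Here we use that $\psi(y_{l,r+1})=h_{l,r}^{-1}y_{l,r}$ and that $\psi$ raises depth by one. Therefore $\Phi(w)\leq|w|\leq S_i<W_i$. Since $T_i=T_{i-1}(S_i+1)$, statement (c$_{i-1}$) forces $w=1$. Thus $z$ is periodic, and $z=1$ by \eqref{periodic}.

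\smallskip
For the two remaining statements, take a string for $x$ of cost $\Phi(x)<W_{i+1}$, and apply $T_i$ steps. Suppose that two consecutive exposed factors survive all of them. They are special letters, and what lies between them is empty or is the interior of one bracket. Its product $p$ satisfies $|p|\leq4B_i$. There are four possible patterns:
\[u^{-1}pu',\qquad u\,p\,u',\qquad u^{-1}pu'^{-1},\qquad u\,p\,u'^{-1}.\]
Let $z$ be $u^{-1}pu'$, $pu'$, $u^{-1}p$ or $p$ respectively. The part of the path labelled $z$ begins and ends in $K$, and the corresponding part of the next string has product $\psi^{-1}(z)$. Repeating this gives $z\in\psi^{T_i}(P)$. So $z=1$ by (b$_i$).

In the first three patterns we could then delete $z$ from the original string, removing the brackets bounded by the deleted letters and all brackets inside those. Each deleted letter of level $l$ saves $W_l$ and exposes weight at most $2B_l$. This contradicts the minimality of the cost. We conclude that
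\begin{equation}\label{pairs}
\text{only the pattern }u\,p\,u'^{-1}\text{ can occur, and then }p=1.
\end{equation}
In particular, among any three consecutive exposed factors at least one dies.

\smallskip
(d$_i$). Use steps of the first kind. If plain factors carry at least half the cost, the first step lowers it by at least a quarter. Otherwise there are $s\geq\Phi(x)/(2W_i)$ exposed letters, and the cost falls by at least $\frac12\lfloor s/3\rfloor\geq\Phi(x)/(12W_i)-1$.

\smallskip
(c$_i$). Let $x$ be a counterexample with $\Phi(x)$ least. We can apply $T_i$ steps of the second kind, and they lead to a non-trivial element of depth at least $T_i\Phi(x)$. If an exposed factor died, this element would be a counterexample of smaller cost. So all exposed factors survive. By \eqref{pairs}, $x$ is then equal to $p_1u^{\pm1}p_2$ or to $p_1uu'^{-1}p_2$, with $|p_1|,|p_2|\leq4B_i$. Hence $x$ is conjugate to $(p_2p_1)u$, $u^{-1}(p_2p_1)$ or $u'^{-1}(p_2p_1)u$. By (b$_i$), $x=1$, a contradiction.
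\end{proof}

\noindent
{\it Proof of Theorem \ref{main}:}
The group $P$ is finitely presented. By Lemma \ref{correct} it contains $G$, and $\psi$ is injective. The numbers $W_i$ tend to infinity, so the statements (c$_i$) show that every non-trivial element of $P$ has finite depth. Since each $P_j$ is torsion-free, so is $P$.

(i) Let $h\in P$ and $n\geq1$, and choose $i$ with $(h_i,n_i)=(h,n)$. By \eqref{lang}, the element $y=y_{i,0}$ satisfies $h=y\,\psi^n(y)^{-1}$. Thus every element is $\psi^n$-twisted conjugate to $1$.

(ii) Conjugate elements have the same image under $\chi$. Conversely, every element of $\Gamma$ has the form $t^kht^{-l}$ with $h\in P$, and so is conjugate to some $ht^{-n}$. If $n>0$, the equation in (i) reads $ht^{-n}=yt^{-n}y^{-1}$. The case $n<0$ follows by taking inverses.

It remains to consider $1\neq h\in P$. Fix $a\in P$ of depth zero, for instance one of the letters $s_c$, and put $j=v(h)<\infty$. By Lemma \ref{correct}, $\psi(h)$ is conjugate in $P$ to $\psi^{j+1}(a)$. Therefore $h$ is conjugate to $a$ in $\Gamma$. \hfill $\square$

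\medskip
\noindent
{\it Proof of Corollary \ref{cor}:}
Take $G$ to be free of rank two. The elements $a$ and $t^n$, $n\in\bz$, represent the conjugacy classes of $\Gamma$ without repetition. So $\Gamma$ is torsion-free, (iii) holds, and (i) holds for the generating set $X\cup\{t\}$.

For an arbitrary finite generating set and large $n$, the number of classes meeting the ball of radius $n$ exceeds by one the size of the image of that ball in $\bz$. The growth series of $\bz$ is rational for every finite generating set, and (ii) follows. \hfill $\square$

\begin{remark}{\em
(i) Let $\phi$ be the automorphism of $\ker\chi$ induced by $t$. Then $R(\phi^n)=1$ for all $n\neq0$, and $\langle\phi\rangle$ permutes the non-trivial conjugacy classes of $\ker\chi$ transitively. Thus the $R_\infty$-property can fail in this extreme way for a torsion-free group with free subgroups, even though the mapping torus of $\phi$ is finitely presented.

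(ii) Anosov \cite[Problem 8.8(b)]{kourovka} asked for a non-cyclic finitely presented group covered by the conjugates of one cyclic subgroup. Corollary \ref{cor} achieves this with two. For a non-cyclic group that maps onto $\bz$, two subgroups are necessary and linear conjugacy growth is the least possible. Our construction relies on that homomorphism. It therefore does not answer Anosov's question, nor does it decide whether an infinite finitely presented group can have only finitely many conjugacy classes.}
\end{remark}

\begin{thebibliography}{99}
\bibitem{bors} J.-C. Birget, A. Yu. Ol'shanskii, E. Rips and M. V. Sapir, Isoperimetric functions of groups and computational complexity of the word problem. Ann. of Math. (2) {\bf 156} (2002) 467--518.
\bibitem{bc} E. Breuillard and Y. de Cornulier, On conjugacy growth for solvable groups. Illinois J. Math. {\bf 54} (2010) 389--395.
\bibitem{bclm} E. Breuillard, Y. Cornulier, A. Lubotzky and C. Meiri, On conjugacy growth of linear groups. Math. Proc. Cambridge Philos. Soc. {\bf 154} (2013) 261--277.
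\bibitem{ceh} L. Ciobanu, A. Evetts and M.-C. Ho, The conjugacy growth of the soluble Baumslag--Solitar groups. New York J. Math. {\bf 26} (2020) 473--495.
\bibitem{fh} A. Fel'shtyn and R. Hill, The Reidemeister zeta function with applications to Nielsen theory and a connection with Reidemeister torsion. K-Theory {\bf 8} (1994) 367--393.
\bibitem{gs} V. Guba and M. Sapir, On the conjugacy growth functions of groups. Illinois J. Math. {\bf 54} (2010) 301--313.
\bibitem{higman} G. Higman, Subgroups of finitely presented groups. Proc. Roy. Soc. London Ser. A {\bf 262} (1961) 455--475.
\bibitem{ho} M. Hull and D. Osin, Conjugacy growth of finitely generated groups. Adv. Math. {\bf 235} (2013) 361--389.
\bibitem{kourovka} E. I. Khukhro and V. D. Mazurov (eds.), {\it Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.
\bibitem{ms} T. Mubeena and P. Sankaran, Twisted conjugacy classes in abelian extensions of certain linear groups. Canad. Math. Bull. {\bf 57} (2014) 132--140.
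\bibitem{os} A. Yu. Ol'shanskii and M. V. Sapir, Non-amenable finitely presented torsion-by-cyclic groups. Publ. Math. Inst. Hautes \'Etudes Sci. {\bf 96} (2003) 43--169.
\bibitem{osin} D. Osin, Small cancellations over relatively hyperbolic groups and embedding theorems. Ann. of Math. (2) {\bf 172} (2010) 1--39.
\bibitem{pw} T. von Puttkamer and X. Wu, On the finiteness of the classifying space for the family of virtually cyclic subgroups. Groups Geom. Dyn. {\bf 13} (2019) 707--729.
\bibitem{rips} E. Rips, Subgroups of small cancellation groups. Bull. London Math. Soc. {\bf 14} (1982) 45--47.
\bibitem{rogers} H. Rogers, Jr., {\it Theory of recursive functions and effective computability}, McGraw-Hill, New York, 1967.
\bibitem{serre} J.-P. Serre, {\it Trees}, Springer-Verlag, Berlin, 2003.
\bibitem{wagner} F. Wagner, Malnormal subgroups of finitely presented groups, preprint, 2024.
\end{thebibliography}
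\end{document}
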